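\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\mm}{/\!/}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\BPn}{BP\langle n\rangle}
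\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\supp}{supp}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1}\ \ \ }

\begin{document}

\title{Chromatic redshift for $\E_3$-ring spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $\E_3$-ring spectrum $R$ with $K(n)_*R\neq 0$ admits a map of $\E_1$-rings to a $2$-periodic Morava $K$-theory of height $n$. To do so, we first show that one can kill a central class of odd degree, or a non-invertible central class, in an algebra of height $n$ without killing the algebra.

We then deduce that $K(n+1)_*K(R)\neq 0$. Thus algebraic $K$-theory raises the height of an $\E_3$-ring by exactly one, at all primes and all heights $n\geq 0$. This was previously known for $\E_\infty$-rings. We determine the chromatic support of $K(R)$ in positive heights and the height of iterated algebraic $K$-theory.
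\end{abstract}

\maketitle

\section{Introduction}

The redshift conjectures of Ausoni and Rognes \cite{AR02}, \cite{AR08} predict that algebraic $K$-theory raises chromatic height by one. They are a principal motivation for the study of topological Hochschild homology ($THH$) of ring spectra, and of its iterates, which receive trace maps from iterated algebraic $K$-theory \cite{CDD}. For periodic ring spectra these traces see little: Stonek \cite{Sto} computed the iterated $THH$ of $KU$ and found that its augmentation ideal is rational. For connective $\E_\infty$-rings of positive height, on the other hand, Zha \cite{Zha} has shown that the torus homotopy fixed points of iterated $THH$ have the predicted height.

The height of $K(R)$ is understood when $R$ is an $\E_\infty$-ring. The upper bound follows from the purity theorem \cite{LMMT}, \cite{CMNN}, which needs no commutativity at all. The lower bound is due to Burklund, Schlank and Yuan \cite{BSY}. Their chromatic Nullstellensatz maps $R$ to a Lubin--Tate theory, for which Yuan \cite{Yuan} had proven redshift. That argument rests on the theory of $\E_\infty$ power operations, and on the fact that pushouts of $\E_\infty$-rings are relative smash products.

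Some commutativity is necessary for the lower bound, since an Eilenberg swindle produces $\E_1$-rings of any height with trivial $K$-theory. Nor is the lower bound a formal consequence of multiplicative structure: Ramzi \cite{Ram} showed that it fails for rigid symmetric monoidal categories. Outside the $\E_\infty$ setting it has been established for particular rings by computation, notably for $\E_3$-forms of $\BPn$ by Hahn and Wilson \cite{HW} and for Morava $K$-theories by Ausoni and Rognes \cite{AR12} and by Angelini-Knoll, Hahn and Wilson \cite{AHW}; see also \cite{ABM}. As noted in the introduction of \cite{Zha}, no general theorem seems to have been available for $\E_m$-rings with $m$ finite.

In this paper we prove redshift for all $\E_3$-rings.

\para{Summary of results} An $\E_3$-ring of height $n$ need not map to a Lubin--Tate theory, because $p$ can be nilpotent in it \cite{Bur}. We show that it maps to the residue field of one. This is \textbf{Theorem \ref{points}} and \textbf{Corollary \ref{points-abs}}: if $R$ is an $\E_3$-ring with $K(n)_*R\neq 0$, then for every sufficiently large algebraically closed field $L$ there is a map of $\E_1$-rings
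\[R\longrightarrow E_n(L)/\m.\]
The target may be given any of its $\E_1$-$E_n(L)$-algebra structures.

Our main result is \textbf{Theorem \ref{redshift}}: for every $\E_3$-ring $R$, every prime and every $n\geq 0$,
\[L_{T(n)}R\neq 0\quad\Longrightarrow\quad L_{T(n+1)}K(R)\neq 0.\]
It follows that the vanishing given by the purity theorem is the only vanishing there is. This is \textbf{Corollary \ref{support}}: if $R$ is $p$-local and $n\geq 1$, then
\[L_{T(n)}K(R)=0\quad\Longleftrightarrow\quad L_{T(n)}R=0\ \text{ and }\ L_{T(n-1)}R=0.\]
In \textbf{Corollary \ref{iterated}} we obtain that the $m$-fold iterated algebraic $K$-theory of an $\E_{m+2}$-ring of height $n$ has height $n+m$.

\para{Remark on trace methods} The passage from Theorem \ref{points} to Theorem \ref{redshift} uses the trace to the topological cyclic homology of connective Morava $K$-theory. The computational input, which we quote as Theorem \ref{ahw}, is due to Angelini-Knoll, Hahn and Wilson. Redshift for Morava $K$-theory is not by itself enough, since an $\E_1$-map does not make the $K$-theory of the target a module over that of the source. We have to follow the class of the free module of rank one. For connective $R$ and $n\geq 1$, the redshift is visible in $THH(R)^{hS^1}$ (Corollary \ref{tcminus}).

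\para{Comment on commutativity} The obvious way to build a residue field is to kill homotopy classes one at a time. Each such quotient costs a level of commutativity, and infinitely many are needed. We work instead with free $\E_1$-quotients $A$ of $R$, and we kill only those classes whose two images in $\pi_*(A\wedge_RA)$ agree. The key observation is that these classes lift to the Hochschild cohomology of $A$ (Lemma \ref{lift}). Hochschild cohomology is always an $\E_2$-ring, so the commutativity needed for the next step is recovered at every stage. The lifting uses the braiding on $R$-modules, and this is why we assume that $R$ is $\E_3$. We do not know whether redshift holds for $\E_2$-rings.

\para{Outline of the paper} Section \ref{s:nil} contains two nilpotence results. In Section \ref{s:kill} we use them to kill elements in algebras over an $\E_3$-ring, and in Section \ref{s:points} we construct the maps to Morava $K$-theory. Section \ref{s:red} proves redshift, and Section \ref{s:cons} draws the consequences.

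\para{Conventions} We use the $\infty$-categories of \cite{HA}. We fix a prime $p$ and a height $n\geq 0$. We write $K(n)$ for Morava $K$-theory, $k(n)$ for its connective version and $T(n)$ for a $v_n$-telescope, with $K(0)=T(0)=H\Q$, $k(0)=H\Z_{(p)}$ and $v_0=p$. A ring spectrum is $T(n)$-acyclic if and only if it is $K(n)$-acyclic \cite[Lemma 2.3]{LMMT}.

For $n\geq 1$, let $L$ be an algebraically closed field of characteristic $p$ and let $E=E_n(L)$ be its Lubin--Tate $\E_\infty$-ring \cite{Ell}, with a unit $u\in E_2$. Fix a map of homotopy ring spectra $BP\to E$. The elements $x_i=v_iu^{1-p^i}$, $0\leq i<n$, form a regular sequence generating the maximal ideal $\m\subset E_0$. We denote by $F$ any $\E_1$-$E$-algebra with
\[F_*=E_*/\m=L[u^{\pm1}].\]
It has the Bousfield class of $K(n)$, and as an $E$-module under $E$ it is equivalent to $E/x_0\wedge_E\dots\wedge_EE/x_{n-1}$. For $n=0$, let $L$ be algebraically closed of characteristic zero, $E=F=HL\wedge KU$ and $\m=0$.

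\section{Nilpotence in \texorpdfstring{$\E_2$}{E2}-rings}\label{s:nil}

\subsection{A variant of the Hopkins--Mahowald theorem}

For $i=0$, the following says that an $\E_2$-ring with $p=0$ is $K(n)$-acyclic, a consequence of the Hopkins--Mahowald theorem (see \cite[Section 4]{MNN}). The general case rests on the same computation of Steinberger.

\begin{prop}\label{hm} Let $n\geq 1$ and $0\leq i\leq n$. Let $Z$ be a $p$-local $\E_2$-ring with a unit-preserving map $BP\to Z$. If $v_i$ lies in the ideal $(v_0,\dots,v_{i-1})$ of $\pi_*Z$, then $K(n)\wedge Z=0$.
\end{prop}

\begin{proof} Suppose $Z\neq 0$. Let $Z'$ be the $\E_2$-ring obtained by pulling back $\tau_{\geq 0}Z\to H\pi_0Z$ to the image of $\Z_{(p)}$ in $\pi_0Z$. The map from $BP$ lifts to $Z'$. The hypothesis still holds in $Z'$, because the coefficients of the relation have positive degree. The cofiber of $Z'\to Z$ is bounded above, hence $K(n)$-acyclic. So we may replace $Z$ by $Z'$. Then there is an $\E_2$-map $Z\to H\Fp$ which is an isomorphism on mod $p$ homology in degree $0$.

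Let $Q_j$ be the Milnor primitive of degree $2p^j-1$, and consider the condition
\begin{itemize}
\item[$(*)_j$] there is $w\in H_{2p^j-1}(Z;\Fp)$ such that $Q_jw\neq 0$ in $H_0(Z;\Fp)=\Fp$.
\end{itemize}
The cofiber sequence $\Sigma^{2p^j-2}k(j)\xrightarrow{v_j}k(j)\to H\Fp$ shows that $(*)_j$ holds if $v_j\cdot 1=0$ in $k(j)_*Z$, and that the converse is true for $j\geq 1$.

In $k(i)_*BP$, the Hurewicz image of $v_j$ is zero for $j<i$ and is $v_i\cdot 1$ for $j=i$. The Hurewicz map $\pi_*Z\to k(i)_*Z$ is $\pi_*Z$-linear, so the hypothesis gives $v_i\cdot 1=0$ in $k(i)_*Z$. Thus $(*)_i$ holds.

The indecomposables of the dual Steenrod algebra $\mathcal A_*$ in degree $2p^j-1$ are spanned by $\bar\tau_j$ (by $\bar\xi_{j+1}$ if $p=2$), and $Q_j$ detects them. So $(*)_j$ says that the image of $H_*(Z;\Fp)\to\mathcal A_*$ contains an indecomposable of that degree. This image is closed under the Dyer--Lashof operation from degree $2p^j-1$ to degree $2p^{j+1}-1$, which is the top operation of an $\E_2$-ring \cite[III]{CLM}. On $\mathcal A_*$ that operation is additive, preserves decomposables, and takes the generator above to the next one up to a unit \cite[III.2.2, III.2.3]{BMMS}. Therefore $(*)_j$ implies $(*)_{j+1}$. We conclude that $v_n\cdot 1=0$ in $k(n)_*Z$, so the ring spectrum $K(n)\wedge Z$ is zero.
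\end{proof}

\subsection{Local systems on James constructions}

Let $JS^q\simeq\Omega S^{q+1}$ be the James construction on $S^q$, $q\geq 2$, with its filtration by the subcomplexes $J_rS^q$. If $M$ is a local system of $F$-modules on $JS^q$, we write $M_r$ for its colimit over $J_rS^q$. In particular, $M_0$ is the stalk. When $n=0$ the prime plays no role, and in this subsection we then take $p=2$. The use of the stages $J_{p^k-1}$ in what follows is borrowed from Devinatz, Hopkins and Smith \cite{DHS}.

\begin{lemma}\label{james1} Let $q$ be even. Then $M_0=0$ in each of the following cases:
\begin{enumerate}
\item the map $\pi_*M_0\to\pi_*M_1$ is zero;
\item $M_{p-1}=0$.
\end{enumerate}
\end{lemma}

\begin{proof} Consider the $\E_2$-ring $Z=E\wedge\Omega^2S^{q+1}_+$. It acts on $M_0$ through $F\wedge_EZ$. We claim that an even class $y\in\pi_*Z$ with $py=0$ acts nilpotently. If $n=0$, then $y=0$. If $n\geq 1$, the localization $Z[y^{-1}]$ is an $\E_2$-ring in which $p=0$. By Proposition \ref{hm} we have $F\wedge_EZ[y^{-1}]=0$, so $y$ is nilpotent in $\pi_*(F\wedge_EZ)$.

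(1) The module $M_1$ is the cofiber of the action on $M_0$ of the bottom class $x\in\pi_{q-1}Z$. So $x$ acts surjectively on $\pi_*M_0$. Graded commutativity gives $2x^2=0$, hence $px^2=0$, and so $x$ also acts nilpotently. Therefore $M_0=0$.

(2) For $p=2$ this follows from (1). Let $p$ be odd and let $G=\Omega J_{p-1}S^q$. The $p$-local cohomology of $J_{p-1}S^q$ is a truncated polynomial algebra of height $p$, and the Eilenberg--Moore spectral sequence gives
\[H_*(G;\Z_{(p)})=\Lambda(x)\otimes\Z_{(p)}[y],\qquad |x|=q-1,\quad |y|=pq-2.\]
This is torsion-free, so $y$ lifts to $\widetilde{BP}_{pq-2}(G)$ and $E_*G$ is free over $E_*[y]$ on $1$ and $x$. In even degrees at most $pq-2$, the reduced $p$-local homology of $\Omega^2S^{q+1}$ consists of a single $\Z/p$ in degree $pq-2$ \cite[III]{CLM}. So the image of $y$ in $\widetilde{BP}_*(\Omega^2S^{q+1})$ is killed by $p$, and $y$ acts nilpotently on $M_0$.

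Let $W$ be the left $E[G]$-module which is the cofiber of right multiplication by $y$ on $E[G]=E\wedge G_+$. The augmentation extends to a map $W\to E$, whose fiber has underlying $E$-module $\Sigma^{q-1}E$. The action of $G$ on this fiber is classified by a map $J_{p-1}S^q\to BGL_1E$. That map is null, because the source has only even cells and $E$ is even. Smashing with $M_0$ over $E[G]$, we get a cofiber sequence
\[\Sigma^{q-1}M_{p-1}\to M_0/y\to M_{p-1}.\]
So $y$ acts invertibly on $M_0$, and $M_0=0$.
\end{proof}

\begin{prop}\label{james2} Suppose there is $c\geq 1$ such that $\pi_*M_r\to\pi_*M_{r+c}$ is zero for all $r\geq 0$. Then $M_0=0$ if $q$ is even, and $M_1=0$ if $q$ is odd.
\end{prop}

\begin{proof} Let $e=p$ if $q$ is even and $e=2$ if $q$ is odd. By James and Toda (see \cite[Chapter 5]{Nei}) there is a $p$-local fiber sequence
\[J_{e-1}S^q\to JS^q\xrightarrow{H}JS^{eq}.\]
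Let $M'$ be the left Kan extension of $M$ along $H$. Then $M'_r$ is the colimit of $M$ over the homotopy pullback $X_r$ of $J_rS^{eq}$ along $H$.

The map $X_r\to JS^q$ is $(eq(r+1)-1)$-connected, and $J_{er+e-1}S^q$ has dimension $\delta=eq(r+1)-q\leq eq(r+1)-2$. So the inclusion of this subcomplex lifts to $X_r$, uniquely up to homotopy, and the lift is an isomorphism on homology in degrees at most $\delta$. By the Serre spectral sequence, $X_r$ has no $p$-local homology above degree $\delta$. The lift is therefore a $p$-local equivalence of simply connected spaces. The colimit of $M$ over a simply connected space $X$ is $M_0\wedge_{\Sph[\Omega X]}\Sph$, which is invariant under such equivalences. We obtain equivalences
\[M'_r\simeq M_{er+e-1}\]
compatible with increasing $r$. In particular, $M'$ satisfies the hypothesis with $\lceil c/e\rceil$ in place of $c$.

For even $q$ we argue by induction on $c$, for all even $q$ at once. The case $c=1$ is Lemma \ref{james1}(1). If $c>1$, then $\lceil c/p\rceil<c$, so $M_{p-1}\simeq M'_0=0$ and Lemma \ref{james1}(2) applies. For odd $q$, the even case applied to $M'$ gives $M_1\simeq M'_0=0$.
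\end{proof}

\section{Killing an element}\label{s:kill}

In this section $R$ is an $\E_3$-$E$-algebra. Left $R$-modules form an $E$-linear presentably $\E_2$-monoidal category under $\wedge_R$. By an \emph{$R$-algebra} we mean an $\E_1$-algebra in this category.

\subsection{Central elements}

Let $A$ be an $R$-algebra, and let $\mathcal B$ be the monoidal category of $A$-bimodules in $R$-modules. The endomorphisms of its unit $A$ form an $\E_2$-$E$-algebra $Z(A)$, the Hochschild cohomology of $A$ over $R$. Evaluation at $1$ is a ring map $Z(A)\to A$. An element of $\pi_*Z(A)$ is invertible if and only if its image in $\pi_*A$ is, since either condition says that the corresponding map of bimodules is an equivalence.

Suppose that $\m$ maps to zero in $\pi_0A$. Then each $x_i$ is null as an $E$-linear self-map of any $A$-module $N$, so $F\wedge_EN$ is a sum of $2^n$ shifts of $N$. In particular,
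\begin{equation}\label{cons} F\wedge_EN=0\quad\Longrightarrow\quad N=0.\end{equation}

\begin{prop}\label{kill} Let $A$ be a non-zero $R$-algebra in which $\m$ maps to zero, and let $z\in\pi_dA$ be in the image of $\pi_dZ(A)$. Suppose that $d$ is odd or that $z$ is not invertible. Then there is a map of $R$-algebras $A\to A'$ with $A'\neq 0$ which sends $z$ to zero.
\end{prop}

\begin{proof} After multiplying by a power of $u$ we may assume $d\geq 1$. Put $q=d+1$. A lift $\zeta\in\pi_dZ(A)$ of $z$ defines a based map from $S^q$ to the space of objects of $\mathcal B$, based at $A$. This extends to a monoidal functor $\xi:JS^q\to\mathcal B$. The colimit $A'$ of $\xi$ is an algebra in $\mathcal B$ \cite[Section 2]{ACB}, that is, an $R$-algebra under $A$. Let $A'_r$ be the colimit over $J_rS^q$. Then $A'_0=A$ and $A'_1$ is the cofiber of $\zeta$, so $z$ maps to zero in $A'$.

Suppose that $A'=0$. Then the unit $R\to A'_c$ is null for some $c\geq 1$. The multiplication $J_rS^q\times J_cS^q\to J_{r+c}S^q$ factors the map of $R$-modules $A'_r\to A'_{r+c}$ as
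\[A'_r\wedge_RR\to A'_r\wedge_RA'_c\to A'_r\wedge_AA'_c\to A'_{r+c},\]
so that map is null for every $r$. Apply Proposition \ref{james2} to the local system $F\wedge_E\xi$ and use (\ref{cons}). If $d$ is odd, we get $A=0$. If $d$ is even, we get $A'_1=0$, so that $z$ is invertible. Both contradict the hypotheses.
\end{proof}

\subsection{Primitive elements}

Since $R$-modules are $\E_2$-monoidal, $A\wedge_RA$ is again an $R$-algebra, and the inclusions $i_1,i_2:A\to A\wedge_RA$ of the two factors are maps of $R$-algebras.

\begin{defn} Let $V$ be an $E$-module. An element of $\pi_*(A\wedge_EV)$ is \emph{primitive} if its images in $\pi_*(A\wedge_RA\wedge_EV)$ under $i_1$ and $i_2$ agree. The primitives form an $E_*$-module $P_*(A;V)$, natural in $A$ and in $V$. We write $P_*(A)=P_*(A;E)$.
\end{defn}

An $R$-algebra $A$ \emph{kills} a map of $R$-modules $f:X\to R$ if the composite $X\to R\to A$ is null. Let $\cF$ be a family of such maps with compact sources, and let $R\to C$ be the cofiber of their sum. We denote by $R\mm\cF$ the free $R$-algebra on the pointed $R$-module $R\to C$. It kills $\cF$, and it maps to every $R$-algebra that does. It has an exhaustive filtration with quotients $(C/R)^{\wedge_Rj}$, $j\geq 0$. The construction takes increasing unions of families to filtered colimits.

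\begin{lemma}\label{lift} Let $A=R\mm\cF$. Then every element of $P_*(A;V)$ is in the image of $\pi_*(Z(A)\wedge_EV)$.
\end{lemma}

\begin{proof} Let $\Omega$ be the fiber of the multiplication $\mu:A\wedge_RA\to A$. It is the cotangent complex of $A$ \cite[7.3.5.1]{HA}: maps of bimodules $\Omega\to N$ correspond to algebra sections of the square-zero extension $A\vee N\to A$. By the universal property of $A$, these are the maps of $R$-modules $C/R\to N$. So $\Omega$ is the free bimodule on $C/R$. Let $j$ be the composite $C/R\to\Omega\to A\wedge_RA$, and note that $\mu j$ is null. Taking bimodule maps from $\Omega\to A\wedge_RA\to A$ to $A$ gives a fiber sequence of $E$-modules
\[Z(A)\longrightarrow A\xrightarrow{\ j^*\rho\ }\map_R(C/R,A).\]
Here $\rho:A\to\map_R(A\wedge_RA,A)$ sends $w$ to the map $a\wedge b\mapsto awb$.

Let $\beta$ be the braiding. Define an $E$-linear map $\Theta:A\wedge_RA\to\map_R(A\wedge_RA,A)$ by sending $\omega:R\to A\wedge_RA$ to
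\[A\wedge_RR\wedge_RA\xrightarrow{1\wedge\omega\wedge 1}A^{\wedge_R4}\xrightarrow{1\wedge 1\wedge\beta}A^{\wedge_R4}\longrightarrow A.\]
Informally, $\Theta(w_1\wedge w_2)$ is $a\wedge b\mapsto aw_1bw_2$. The braiding is natural, $E$-linear and trivial on the unit. Hence $\Theta i_1\simeq\rho$, while $\Theta i_2$ sends $w$ to $a\wedge b\mapsto abw$. The latter factors through $\mu^*$, so $j^*\Theta i_2$ is null. We conclude that
\[j^*\rho\simeq j^*\Theta\circ(i_1-i_2).\]
After smashing with $V$, this map vanishes on primitives.
\end{proof}

The next lemma lets us return to an algebra of the form $R\mm\cF$ after killing a primitive.

\begin{lemma}\label{fraction} Let $A\to A'$ be a map of $R$-algebras sending $z\in P_d(A)$ to zero. There is a map $f:X\to R$ with $X$ compact such that $A'$ kills $f$, and such that $z$ maps to zero in every $R$-algebra under $A$ which kills $f$.
\end{lemma}

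\begin{proof} Let $X'$ be the pullback of the unit $R\to A$ and $z:\Sigma^dR\to A$, with its projection $f':X'\to R$. Then $A'$ kills $f'$. The module $A\wedge_RX'$ is the pullback of
\[A\xrightarrow{i_1}A\wedge_RA\xleftarrow{1\wedge z}\Sigma^dA.\]
Since $z$ is primitive, the classes $z\in\pi_dA$ and $1\in\pi_d\Sigma^dA$ have the same image. So $z=(1\wedge f')_*\theta$ for some $\theta\in\pi_d(A\wedge_RX')$. Choose a compact $X$ with a map $X\to X'$ such that $\theta$ lifts to $A\wedge_RX$, and let $f$ be the restriction of $f'$. If $A''$ is an algebra under $A$ which kills $f$, then $1\wedge f:A''\wedge_RX\to A''$ is null, so $z$ maps to zero in $A''$.
\end{proof}

\section{Maps to Morava \texorpdfstring{$K$}{K}-theory}\label{s:points}

The goal of this section is the following

\begin{theorem}\label{points} Let $\lambda$ be an infinite cardinal smaller than the cardinality of $L$. Let $R$ be an $\E_3$-$E$-algebra such that $R\wedge_EF\neq 0$ and such that the $E_*$-module $\pi_*R$ is generated by at most $\lambda$ elements. Then there is a map of $\E_1$-$E$-algebras $R\to F$.
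\end{theorem}

We first construct an $R$-algebra whose only primitives are the scalars. Then we use it to build a module of rank one.

\subsection{An algebra with few primitives}

Let $R$ be as in Theorem \ref{points}.

\begin{prop}\label{scalars} There is a family $\cF$ containing $x_0,\dots,x_{n-1}:R\to R$ such that $A=R\mm\cF$ is non-zero and $P_*(A)=F_*$.
\end{prop}

\begin{proof} Call a family $\cF$ \emph{admissible} if it contains the $x_i$, has at most $\lambda$ members, and $R\mm\cF\neq 0$. The family $\cF_0=\{x_0,\dots,x_{n-1}\}$ is admissible, because the non-zero $R$-algebra $R\wedge_EF$ kills it. A union of a chain of at most $\lambda$ admissible families is admissible, since a filtered colimit of non-zero rings is non-zero.

Let $\cF$ be admissible and $A=R\mm\cF$. As $E_*$ is noetherian, the $E$-modules whose homotopy has at most $\lambda$ generators are closed under cofibers, retracts and sums of size at most $\lambda$. So $A$ is one of them, and $\pi_*A$ is an $F_*$-algebra of dimension at most $\lambda$.

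We claim that for each $z\in P_d(A)$ there is an admissible family $\cF\cup\{f\}$ such that the image of $z$ in $\pi_*(R\mm(\cF\cup\{f\}))$ lies in $F_*$. If $d$ is odd, put $c=0$. If $d$ is even, we may assume $d=0$, and we choose $c\in L$ such that $z-c$ is not invertible. Such a $c$ exists by Amitsur's counting argument. Indeed, otherwise the elements $(z-c)^{-1}$, $c\in L$, would be linearly dependent. Then $z$ would satisfy a non-zero polynomial, and a product of units would vanish.

In both cases $z-c$ lifts to $Z(A)$ by Lemma \ref{lift}, so by Proposition \ref{kill} it dies in a non-zero $R$-algebra $A'$ under $A$. Let $f$ be given by Lemma \ref{fraction} for $z-c$. Then $R\mm(\cF\cup\{f\})$ maps to $A'$, so it is non-zero, and $z=c$ in it. This proves the claim.

Given an admissible $\cF_j$, apply the claim by transfinite induction to the images of a homogeneous $F_*$-basis of $P_*(R\mm\cF_j)$. We obtain an admissible $\cF_{j+1}\supset\cF_j$ such that the map $P_*(R\mm\cF_j)\to P_*(R\mm\cF_{j+1})$ has image $F_*$. Primitives commute with filtered colimits, so the union of the $\cF_j$ is as required.
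\end{proof}

\begin{prop}\label{scalarsF} For $A$ as in Proposition \ref{scalars}, we have $P_*(A;F)=F_*$.
\end{prop}

\begin{proof} There is nothing to prove if $n=0$. Choose $\tau_i\in\pi_1(A\wedge_EE/x_i)$ with boundary $1\in\pi_0A$. Then $\pi_*(A\wedge_EF)$ is a free left $\pi_*A$-module on the ordered products $\tau_S$, for $S\subset\{0,\dots,n-1\}$. The Bockstein $E/x_i\to\Sigma E\to\Sigma E/x_i$ induces an operator $\partial_i$ on this module. It preserves primitives, and it sends $a\tau_S$ to $\pm a\tau_{S\setminus i}$ if $i\in S$ and to zero otherwise. We will use the following remark: if $g:V\to F$ is such that $A\wedge_Eg$ is a split injection of $A$-modules, then $A\wedge_RA\wedge_Eg$ is split injective too, so a class in $\pi_*(A\wedge_EV)$ is primitive whenever its image under $g$ is. Taking $V=E$, we get $P_*(A;F)\cap\pi_*A=F_*$.

Suppose there is a homogeneous primitive outside $\pi_*A$. Applying suitable operators $\partial_i$, we get a primitive
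\[w=a+\sum_jc_j\tau_j\]
in which some $c_j$ is non-zero. Each $c_j=\pm\partial_jw$ is primitive, so it lies in $F_*$. Let $i$ be the largest index with $c_i\neq 0$. After rescaling, $w$ has degree $1$, all $c_j$ lie in $L$, and $c_i=1$. Choose lifts $\tilde c_j\in E_0$ and put
\[x=x_i+\sum_{j<i}\tilde c_jx_j.\]
These coefficients define a map from $E/x$ to the cofiber of $(x_j)_j:E^{\vee n}\to E$, and hence a map $g:E/x\to F$ under $E$. It takes a class $\tau\in\pi_1(A\wedge_EE/x)$ with boundary $1$ to $a'+\sum c_j\tau_j$ for some $a'\in\pi_1A$. Adding $a-a'$ to $\tau$, we arrange that $g_*\tau=w$. As $c_i=1$, the map $A\wedge_Eg$ is split injective. So $\tau$ is primitive.

By Lemma \ref{lift}, $\tau$ lifts to $\pi_1(Z(A)\wedge_EE/x)$. The boundary of the lift is an element $b\in\pi_0Z(A)$ with $bx=0$. It maps to $1\in\pi_0A$, so it is invertible, and $x=0$ in $\pi_0Z(A)$. This says that $v_i\in(v_0,\dots,v_{i-1})$ in $\pi_*Z(A)$. By Proposition \ref{hm}, $Z(A)$ is $K(n)$-acyclic, and then so is its module $A$. Hence $F\wedge_EA=0$, which contradicts (\ref{cons}).
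\end{proof}

\subsection{A module of rank one}

The following lemma concerns $\E_1$-rings only. Its first step is Ringel's simplification argument \cite[1.2]{Rin}.

\begin{lemma}\label{fork} Let $\Lambda$ be an $\E_1$-ring, and let $i_1,i_2:B\to B'$ be maps of $\E_1$-rings under $\Lambda$. Suppose that $\pi_*\Lambda$ contains $F_*$ as a subring, and that this subring maps isomorphically onto the equalizer of $i_1,i_2:\pi_*B\to\pi_*B'$. Then there is a left $\Lambda$-module $M$ such that $\pi_*M$ is free over $F_*$ on one generator of degree $0$.
\end{lemma}

\begin{proof} Consider the abelian category whose objects consist of a graded left $\pi_*B$-module $N$, a graded left $\pi_*B'$-module $N'$, and two maps $N\to N'$ which are semilinear over $i_1$ and $i_2$ respectively. The formula
\[h(Y)=\big(\pi_*(B\wedge_\Lambda Y)\rightrightarrows\pi_*(B'\wedge_\Lambda Y)\big)\]
defines a homological functor from $\Lambda$-modules to this category, which preserves filtered colimits. Let $S=h(\Lambda)$. A map from a shift of $S$ to $(N\rightrightarrows N')$ is a homogeneous element of the equalizer. So by hypothesis every non-zero map between shifts of $S$ is an isomorphism.

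Call an object \emph{unipotent} if it has a finite filtration whose quotients are shifts of $S$. A non-zero map from a shift of $S$ to a unipotent object is injective with unipotent cokernel. To see this, take the smallest stage of the filtration containing the image; the map to the top quotient of that stage is non-zero, hence an isomorphism. It follows by induction on the number of cells that $h(Y)$ is unipotent for every finite cell module $Y$, because $h$ takes each attaching map either to zero or to such an injection.

For $y\in\pi_*Y$, write $\bar y$ for its image in $\pi_*(B\wedge_\Lambda Y)$. Let $Y$ be any module with a class $\iota\in\pi_0Y$ such that $\bar\iota\neq 0$, and let $y\in\pi_dY$. We claim that for some $c\in F_d$, the class $\bar\iota$ remains non-zero after attaching a cell to $Y$ along $y-c\iota$.

If $\bar y=c\bar\iota$ for some $c\in F_d$, then that $c$ works. Otherwise take $c=0$. If $\bar\iota$ died, we would have $\bar\iota=b\bar y$ for some $b\in\pi_*B$. The classes $\iota$ and $y$, and this relation, come from a finite cell module $Y'$ over $Y$. The map $\Sigma^dS\to h(Y')$ defined by $y$ is non-zero, hence injective. As $\bar\iota$ lies in the equalizer, injectivity gives $i_1b=i_2b$. So $b$ is a non-zero element of $F_*$ and $\bar y=b^{-1}\bar\iota$, contrary to assumption. This proves the claim.

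Start with $Y_0=\Lambda$ and $\iota=1$. Construct $Y_j\to Y_{j+1}$ by applying the claim, by transfinite induction, to the images of all homogeneous elements of $\pi_*Y_j$. Let $M$ be the colimit of the $Y_j$. Then $\iota$ is non-zero in $\pi_0M$ and generates $\pi_*M$ over $F_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{points}] Let $A$ be as in Proposition \ref{scalars}, and put
\[\Lambda=R\wedge_EF^{\op},\qquad B=A\wedge_EF^{\op},\qquad B'=(A\wedge_RA)\wedge_EF^{\op}.\]
By Proposition \ref{scalarsF}, Lemma \ref{fork} applies. It gives an $R$-$F$-bimodule $M$ in $E$-modules which is free of rank one as a right $F$-module. The left action is a map of $\E_1$-$E$-algebras $R\to\mathrm{End}_F(M)\simeq F$.
\end{proof}

\begin{cor}\label{points-abs} Let $R$ be an $\E_3$-ring with $K(n)\wedge R\neq 0$. If $L$ is uncountable and has larger cardinality than $\pi_*R$, then there is a map of $\E_1$-rings $R\to F$.
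\end{cor}

\begin{proof} The spectrum $R$ can be built from at most $\lambda=\max(\aleph_0,|\pi_*R|)$ cells, and $F\wedge R\neq 0$. Apply Theorem \ref{points} to $E\wedge R$.
\end{proof}

\begin{remark} For $\E_\infty$-rings, \cite[Theorem D]{BSY} gives the stronger conclusion of an $\E_\infty$-map to a Lubin--Tate theory. That proof also kills classes of odd degree in a small object argument. Earlier, Mathew \cite{Mat} constructed residue fields for rational $\E_\infty$-rings satisfying a noetherian hypothesis. Our functor $h$ is modeled on the homological residue fields of Balmer, Krause and Stevenson \cite{BKS}.
\end{remark}

\begin{remark} Since $K_0(F)=\Z$, Corollary \ref{points-abs} shows that $\Z\to K_0(R)$ is split injective. The analogous statement with $H\Fp$ in place of $K(n)$ is false even for $\E_\infty$-rings, because $K_0(H\Fp^{tC_p})=\Z/p$. See \cite{Rie} for the question of residue fields in that setting.
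\end{remark}

\section{Redshift}\label{s:red}

\subsection{The syntomic cohomology of Morava \texorpdfstring{$K$}{K}-theory}

Let $n\geq 1$. Fix an $\E_3$-$MU$-algebra form of $\BPn$ \cite{HW} and an $\E_1$-$MU$-algebra structure on $MU/(v_0,\dots,v_{n-1})$ \cite{Ang}. From now on $k(n)$ denotes the $\E_1$-$\BPn$-algebra $\BPn\wedge_{MU}MU/(v_0,\dots,v_{n-1})$. Let $\Sph_{W(L)}$ be the spherical Witt vectors of $L$ \cite[5.2.7]{Ell}, and put
\[\kappa=\Sph_{W(L)}\wedge k(n),\qquad\text{so that}\quad\pi_*\kappa=L[v_n].\]

We recall the filtrations of \cite{HRW}. For a spectrum $X$, let
\[\fil^*_\ev X=\Tot\,\tau_{\geq 2*}(MU^{\wedge\bullet+1}\wedge X).\]
A class in $\pi_s\gr^i$ has \emph{degree} $s$ and \emph{weight} $2i-s$. For $I=(v_0,\dots,v_n)$ there is a commutative $\gr_\ev\Sph$-algebra $\gr_\ev\Sph/I$, finite as a module, and we write $(-)/I$ for base change to it. It contains a class $v=v_{n+1}$ of weight $0$ and degree $d=2p^{n+1}-2$.

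The $MU$-based motivic filtrations \cite[Section 4 and Appendix A]{HRW}, \cite[Section 2.1]{AHW} can be computed, after $p$-completion, by descent along an evenly faithfully flat map of cyclotomic $\E_\infty$-rings $THH(MU)\to U$ with $U$ even and connective. We may replace $U$ by $MU\wedge U$, where $MU$ has the trivial cyclotomic structure. Then
\[N^\bullet=THH(\kappa)\wedge_{THH(MU)}U^{\wedge_{THH(MU)}\bullet+1}\]
is a cosimplicial even cyclotomic spectrum which is a module over the trivial cyclotomic ring $MU^{\wedge\bullet+1}$. The filtrations on $THH(\kappa)$, $TC^-(\kappa)$ and $TP(\kappa)$ are obtained by applying $\Tot\,\tau_{\geq 2*}$ to the even spectra $N^\bullet$, $(N^\bullet)^{hS^1}$ and $(N^\bullet)^{tS^1}$. Finally, $\fil^*TC(\kappa)$ is the fiber of
\[\varphi-\can:\fil^*TC^-(\kappa)\to\fil^*TP(\kappa).\]
All of these are modules over $\fil^*_\ev\Sph$, and the same definitions apply to $k(n)$.

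Let $H=\pi_*(\gr\,THH(k(n))/I)$. The object $\gr\,TP(k(n))/I$ has a complete $t$-adic filtration $\Fil^j$, with $\Fil^0=\gr\,TC^-(k(n))/I$. The homotopy of its associated graded is $H[t^{\pm1}]$, where $t$ has degree $-2$ and weight $0$. We need the following part of the computation of the syntomic cohomology of $k(n)$.

\begin{theorem}[Angelini-Knoll--Hahn--Wilson {\cite[Sections 2--4]{AHW}}]\label{ahw} \
\begin{enumerate}
\item Additively $H=\bar H\otimes\Fp[\nu]$, where $\nu=\mu^{p^{n+1}}$ and
\[\bar H=\Lambda(\varepsilon_0,\dots,\varepsilon_{n-1})\otimes\Fp[\mu]/(\mu^{p^n})\otimes\Lambda(\lambda_{n+1}).\]
The degree and weight are $(2p^i-1,-1)$ for $\varepsilon_i$, $(2,0)$ for $\mu$, and $(d+1,1)$ for $\lambda_{n+1}$.
\item The class $v$ raises the $t$-adic filtration by one, and acts on the associated graded as $t\nu$, up to a unit.
\item There is an isomorphism $\pi_*(\gr\,TP(k(n))/(I,v))\cong H[\nu^{-1}]$ under which $\varphi$ becomes the composite
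\[\pi_*(\gr\,TC^-(k(n))/(I,v))\to H\to H[\nu^{-1}].\]
\end{enumerate}
\end{theorem}

With $k(n)$ in place of $\kappa$, the next statement is \cite[Theorem 4.4.3]{AHW}. We give the deduction because we need it over the large field $L$.

\begin{prop}\label{unit} In $\pi_*(\gr\,TC(\kappa)/I)$ we have $v^r\cdot 1\neq 0$ for all $r\geq 0$.
\end{prop}

\begin{proof} The top degree of $\Lambda(\varepsilon_0,\dots,\varepsilon_{n-1})\otimes\Fp[\mu]/(\mu^{p^n})$ is $\sum_{i=1}^n(2p^i-1)<d-1$. So $\bar H$ is concentrated in degrees less than $2d$, and in degree $d+1$ the group $H$ is spanned by $\lambda_{n+1}$.

We work first with $k(n)$. Let $G^-$ and $G$ be the reductions of $\gr\,TC^-$ and $\gr\,TP$ modulo $(I,v)$, and let $G^j$ be the cofiber of $v:\Fil^{j-1}\to\Fil^j$, with the appropriate shift. By Theorem \ref{ahw}(2), $G^j$ has a complete filtration with associated graded $t^j\bar H[t]$. So its homotopy lies in degrees less than $2d-2j$. The map $\can:G^-\to G$ factors through $G^0$, so it vanishes in degrees at least $2d$. In the same degrees, the cofiber sequence $G^1\to G^-\to\gr\,THH(k(n))/I$ shows that $\pi_*G^-\to H$ is bijective, and $H\to H[\nu^{-1}]$ is bijective too. By Theorem \ref{ahw}(3), $\varphi$ is bijective in degrees at least $2d$.

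Now pass to $\kappa$. The $p$-completion of $THH(\Sph_{W(L)})$ is $\Sph_{W(L)}$ with the trivial circle action, and its cyclotomic Frobenius induces the Frobenius automorphism of $L$. So $H$ is replaced by $L\otimes H$. The filtrations of $G^-$ and $G$ just used have associated graded finite in each degree, so $\pi_*G^-$ and $\pi_*G$ are also tensored with $L$. The map $\can$ is extended linearly and $\varphi$ semilinearly. As $L$ is perfect, $\varphi-\can$ is still bijective in degrees at least $2d$. Hence $\pi_*(\gr\,TC(\kappa)/(I,v))$ vanishes in those degrees, and multiplication by $v$ on $\pi_*(\gr\,TC(\kappa)/I)$ is injective on classes of degree at least $d$.

It remains to see that $v\cdot 1\neq 0$. Its image in $\Fil^0/\Fil^2$ comes from a unit multiple of $t\nu$ in $\Fil^1/\Fil^2$. A class of $L\otimes H$ with that boundary would have degree $d+1$ and weight $-1$, and there is no such non-zero class.
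\end{proof}

We translate this into a statement about spectra. A related argument is used in \cite[Section 4.4]{AHW} to prove redshift for $K(n)$.

\begin{prop}\label{detect} Let $X$ be a $p$-local spectrum which is $K(i)$-acyclic for $0\leq i<n$ and for $i=n+1$. Then the unit $\Sph\to TC(\kappa)/p$ does not factor through $X$.
\end{prop}

\begin{proof} We first show that every class in $\pi_*(\gr_\ev X/I)$ is killed by a power of $v$. Let $X_s=MU^{\wedge s}\wedge X$. The spectrum $MU[v_{n+1}^{-1}]/v_n\wedge X_s$ is a module over $MU_{(p)}[v_{n+1}^{-1}]$, so it is local with respect to $K(0)\vee\dots\vee K(n+1)$ \cite{Rav}. It is $K(n)$-acyclic because $MU/v_n$ is, and it is acyclic for the other summands by hypothesis. So it is zero, and $v_n$ acts bijectively on $MU_*(X_s)[v_{n+1}^{-1}]$. The Koszul homology of $MU_*(X_s)$ with respect to $I$ is killed by $v_n$, so it vanishes after inverting $v_{n+1}$.

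Now $\gr_\ev X/I$ is the totalization of a cosimplicial object whose $s$-th term is $\tau_{[2*,2*+1]}(MU\wedge X_s)/I$. The homotopy of this term is built from the Koszul homology above. So it is $v$-power torsion, and it is concentrated in weights between $-n-2$ and $0$. Only finitely many $s$ contribute to a given weight of the totalization, and $v$ preserves weights. This proves the assertion.

Suppose that the unit factors through a map $X\to TC(\kappa)/p$. The module structure of $N^\bullet$ gives a cosimplicial map
\[MU^{\wedge\bullet+1}\wedge X\to TC(N^\bullet)/p.\]
This is a map to $(N^\bullet)^{hS^1}/p$ together with a homotopy between its composites with $\varphi$ and $\can$. For an even spectrum $Q$ we have $\tau_{\geq 2i}(Q/p)\simeq(\tau_{\geq 2i}Q)/p$. So applying $\Tot\,\tau_{\geq 2*}$ yields a map of $\fil^*_\ev\Sph$-modules
\[\fil^*_\ev X\to(\fil^*TC(\kappa))/p,\]
and by naturality the unit of the target factors through it. Pass to associated graded objects and reduce modulo $I$. Since $p=0$ in $\gr_\ev\Sph/I$, we can compose further to obtain a map of $\gr_\ev\Sph/I$-modules
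\[\gr_\ev X/I\to\gr\,TC(\kappa)/I\]
with $1$ in its image. Then $1$ is killed by a power of $v$, which contradicts Proposition \ref{unit}.
\end{proof}

\subsection{The main theorem}

We will use the purity theorem \cite{LMMT}, \cite{CMNN} in the following form. If $j\geq 1$, then a map of $\E_1$-rings which is a $T(j-1)\vee T(j)$-equivalence induces a $T(j)$-equivalence on algebraic $K$-theory. For $j=1$, one must read $\Sph[1/p]$ for $T(0)$; this makes no difference for $p$-local rings.

\begin{theorem}\label{redshift} Let $R$ be an $\E_3$-ring and let $n\geq 0$. If $L_{T(n)}R\neq 0$, then $L_{T(n+1)}K(R)\neq 0$. Equivalently, $K(n)_*R\neq 0$ implies $K(n+1)_*K(R)\neq 0$.
\end{theorem}

\begin{proof} The two statements are equivalent because $R$ and $K(R)$ are ring spectra.

Let $n=0$. Corollary \ref{points-abs} gives a unit-preserving map $K(R)\to K(F)$, where $F$ is a non-zero rational $\E_\infty$-ring. By \cite[Theorem E]{BSY} the ring $L_{T(1)}K(F)$ is non-zero. So its unit is non-zero, and $L_{T(1)}K(R)\neq 0$.

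Let $n\geq 1$, and suppose that $K(R)$ is $T(n+1)$-acyclic. By Burklund \cite{Bur} there is a generalized Moore spectrum $V$ of type $n$ with an $\E_3$-ring structure. Then $K(n)_*(R\wedge V)\neq 0$, and the $K(R)$-module $K(R\wedge V)$ is $T(n+1)$-acyclic. Replacing $R$ by $R\wedge V$, we may assume that $p$ is nilpotent in $\pi_0R$ and that $R$ is $T(i)$-acyclic for $i<n$.

Let $r=\tau_{\geq 0}R$. The map $r\to R$ is a $T(i)$-equivalence for all $i\geq 1$. Purity applied to $r\to R$ shows that $K(r)$ is $T(n+1)$-acyclic. Purity applied to $r\to 0$ shows that $K(r)$ is $T(i)$-acyclic for $1\leq i<n$. Thus $X=K(r)/p$ satisfies the hypotheses of Proposition \ref{detect}.

Choose $L$ as in Corollary \ref{points-abs}. There is a map of $\E_3$-rings $\BPn\to E_n(\overline{\mathbb F}_p)$ \cite[Section 5]{BHLS}, and hence one to $E$. We take
\[F=E\wedge_{\BPn}k(n).\]
Since $E$ is an $\E_\infty$-$\Sph_{W(L)}$-algebra, the map $k(n)\to F$ extends to a map of $\E_1$-rings $\kappa\to\tau_{\geq 0}F$. It makes $\tau_{\geq 0}F$ a free $\kappa$-module on the even classes $u^j$, $0\leq j<p^n-1$. So restriction of scalars defines a transfer $K(\tau_{\geq 0}F)\to K(\kappa)$ which sends the unit to $p^n-1$ times the unit.

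Corollary \ref{points-abs} gives a map of $\E_1$-rings $R\to F$, and hence one $r\to\tau_{\geq 0}F$. The composite
\[K(r)\to K(\tau_{\geq 0}F)\to K(\kappa)\to TC(\kappa)\]
sends the unit to $p^n-1$ times the unit. As $p^n-1$ is prime to $p$, the unit of $TC(\kappa)/p$ factors through $X$. This contradicts Proposition \ref{detect}.
\end{proof}

\section{Chromatic support and iterated algebraic \texorpdfstring{$K$}{K}-theory}\label{s:cons}

The \emph{support} of a spectrum $X$ is the set $\supp X$ of those $n\geq 0$ with $L_{T(n)}X\neq 0$. If it is non-empty, its supremum is the \emph{height} of $X$. The support of an $\E_3$-ring need not be an interval, so the following says more than a statement about heights.

\begin{cor}\label{support} Let $R$ be an $\E_3$-ring. Let $n\geq 2$, or let $n=1$ and suppose that $R$ is $p$-local. Then $n\in\supp K(R)$ if and only if $n\in\supp R$ or $n-1\in\supp R$.
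\end{cor}

\begin{proof} The ``only if'' part is the purity theorem. If $n-1\in\supp R$, apply Theorem \ref{redshift}. Suppose that $n\in\supp R$. The spectrum $THH(R)$ is the factorization homology of $R$ over $S^1\times\mathbb R^2$ with the product framing. This manifold has a framed embedding into $\mathbb R^3$, as a tubular neighborhood of the unknot with one full twist. Together with the trace, this gives unit-preserving maps $K(R)\to THH(R)\to R$. So the unit of $L_{T(n)}K(R)$ is non-zero.
\end{proof}

For example, let $V$ be a generalized Moore spectrum of type $n\geq 1$ with an $\E_3$-ring structure. Then $L_{T(n)}V$ has support $\{n\}$, and the positive part of the support of $K(L_{T(n)}V)$ is exactly $\{n,n+1\}$.

\begin{cor}\label{iterated} Let $m\geq 1$, and let $R$ be an $\E_{m+2}$-ring of height $n\geq 0$. Then the $m$-fold iterated algebraic $K$-theory $K^{(m)}(R)$ has height $n+m$.
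\end{cor}

\begin{proof} For $m=1$, the lower bound is Theorem \ref{redshift} and the upper bound is the purity theorem. Algebraic $K$-theory takes $\E_{j+1}$-rings to $\E_j$-rings, so the general case follows by induction.
\end{proof}

\begin{cor}\label{tcminus} Let $R$ be a connective $\E_3$-ring, and let $n\geq 1$ be in the support of $R$. Then $n+1$ is in the support of $TC(R)$ and in the support of $THH(R)^{hS^1}$.
\end{cor}

\begin{proof} The spectra $K(\pi_0R)$ and $TC(\pi_0R)$ are modules over $K(\Z)$, so they are $T(n+1)$-acyclic by Mitchell's theorem \cite{Mit}. By \cite[7.0.0.2]{DGM}, the trace $K(R)\to TC(R)$ is then a $T(n+1)$-equivalence, and the first assertion follows from Theorem \ref{redshift}. After $p$-completion, $TC(R)$ is the fiber of a map $THH(R)^{hS^1}\to THH(R)^{tS^1}$ \cite{NS}. The target is a module over the source, so the source cannot be $T(n+1)$-acyclic.
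\end{proof}

\begin{remark} Connectivity cannot be dropped from Corollary \ref{tcminus}. By \cite{Sto}, the augmentation $THH(KU)\to KU$ is a $p$-adic equivalence. So $THH(KU)^{hS^1}$ is $p$-adically a $KU$-module and is $T(2)$-acyclic, although $K(KU)$ has height $2$. This is why the proof of Theorem \ref{redshift} passes to connective covers before applying the trace.
\end{remark}

\end{document}
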